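\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{con}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\begin{center}
\large Almost homogeneous manifolds and the constant in\\ Gromov's almost flat manifold theorem
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a closed Riemannian $n$-manifold with $|\sec|\cdot\diam^2\leq n^{-Cn}$ is diffeomorphic to an infranilmanifold, where $C$ is an absolute constant. The classical constant, due to Gromov and Buser--Karcher, is $\exp(-\exp(\exp n^2))$.

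More generally, if a complete simply connected $n$-manifold with $|\sec|\leq 1$ has a discrete group of isometries whose quotient has diameter at most $n^{-Cn}$, then it is diffeomorphic to a nilpotent Lie group on which the group acts by affine maps.
\end{abstract}

\section{Introduction}

A closed Riemannian manifold $M$ is called \textit{$\varepsilon$-flat} if $\max|\sec|\cdot\diam(M)^2\leq\varepsilon$. An \textit{affine map} of a Lie group is an automorphism followed by a left translation. An \textit{infranilmanifold} is the quotient of a simply connected nilpotent Lie group by a freely acting group of affine maps that contains a cocompact lattice of left translations with finite index. The two notions are linked by the work of Mikhail Gromov and Ernst Ruh \cite{Gr,Ruh}.

\begin{theorem}\label{thm:gr}
(Gromov--Ruh) For each $n$ there is $\varepsilon>0$ such that every $\varepsilon$-flat $n$-manifold is diffeomorphic to an infranilmanifold.
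\end{theorem}

Let $\varepsilon(n)$ be the supremum of the admissible values of $\varepsilon$. We are interested in the problem of how fast $\varepsilon(n)$ decays. The best explicit constant known to us is the one in the account of Gromov's proof by Peter Buser and Hermann Karcher \cite{BK}.

\begin{theorem}
(Gromov, Buser--Karcher) If $\varepsilon=\exp(-\exp(\exp n^2))$, every $\varepsilon$-flat $n$-manifold is finitely covered by a nilmanifold.
\end{theorem}

Later proofs and extensions, such as \cite{Rong,HKRX,ZZ}, argue by compactness and give no constant. In the other direction, the standard examples only force polynomial decay.

\begin{example}\label{ex:sol}
Let $B\in GL(2k,\mathbb Z)$ be the companion matrix of $x^{2k}-3x^k+1$. It is diagonalizable over $\mathbb C$, with eigenvalues of modulus $e^{\pm a}$, where $0<a<1/k$. Its mapping torus carries metrics $dt^2+\delta^2\sum_i e^{\pm2at}dx_i^2$ with $t\in[0,1]$. They have $|\sec|\leq a^2$, and diameter less than $1$ for small $\delta$. The fundamental group is not virtually nilpotent. Multiplying by a short circle when $n$ is even, we get $\varepsilon(n)\leq 4/(n-2)^2$ for $n\geq3$.
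\end{example}

Our main result replaces the triple exponential by a single one.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $n\geq2$, every $n^{-Cn}$-flat $n$-manifold is diffeomorphic to an infranilmanifold.
\end{theorem}

The proof does not use Theorem \ref{thm:gr}.

\subsection{Almost homogeneous manifolds}

The universal cover of an almost flat manifold has a discrete group of isometries with very small quotient. Sergio Zamora studied such actions on general metric spaces \cite{Z}, using the theory of approximate groups \cite{BGT}.

\begin{theorem}
(Zamora) Let $X_i$ be proper geodesic spaces and $G_i\leq\iso(X_i)$ discrete groups with $\diam(X_i/G_i)\to0$. Then any pointed Gromov--Hausdorff limit of the spaces $X_i$ is a nilpotent group with an invariant metric.
\end{theorem}

Under a curvature bound the space itself is a nilpotent group, below an explicit threshold.

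\begin{theorem}\label{thm:equiv}
There is an absolute constant $C$ with the following property. Let $X$ be a complete simply connected $n$-manifold with $n\geq 2$ and $|\sec|\leq1$. Let $G\leq\iso(X)$ be a discrete group with $\diam(X/G)\leq n^{-Cn}$. Then $X$ is diffeomorphic to a nilpotent Lie group in such a way that $G$ acts by affine maps, and a subgroup of finite index acts by left translations.
\end{theorem}

The action need not be free. With an unspecified constant, this is the known almost flat theorem for orbifolds (see \cite{Ding}).

\subsection{The role of holonomy}

All the exponential loss in Theorem \ref{thm:equiv} comes from passing to a finite cover. When the holonomy is almost trivial, a polynomial constant suffices.

\begin{theorem}\label{thm:poly}
There is an absolute constant $C_1$ such that the following holds for $n\geq2$ and $\kappa=n^{-C_1}$. Let $(M,p)$ be a closed $n$-manifold with $\diam(M)\leq1$, $|\Rm|\leq\kappa$ and $|\nabla\Rm|\leq\kappa$. Assume parallel transport around every loop at $p$ of length $\leq8$ is within $\kappa$ of the identity. Then $M$ is diffeomorphic to $\Lambda\backslash N$, with $\Lambda$ a lattice in a simply connected nilpotent Lie group $N$, in such a way that every isometry of $M$ lifts to an affine map of $N$.
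\end{theorem}

Statements of this kind, without the polynomial dependence on $n$, appear in \cite{Ruh,Gh,ACGR}.

\subsection{Further problems}

We do not determine the order of $\varepsilon(n)$: a gap remains between Theorem \ref{thm:main} and Example \ref{ex:sol}. We expect the example to be closer to the truth.

\begin{con}
There is an absolute constant $C$ such that $\varepsilon(n)\geq n^{-C}$ for all $n\geq2$.
\end{con}

\subsection{Summary}

Some of our steps have counterparts in \cite{Z}, where the short isometries are treated as a local group. There, iterated commutators show that this local group acts almost by translations \cite[Section 5]{Z}, its relations are converted into a covering space \cite[Section 2.5]{Z}, and its nilpotent structure is found by repeatedly dividing by a shortest element, which is central \cite[Section 7]{Z}. These steps have their roots in \cite{Gr,BK,BGT}. In \cite{Z} they rely on passing to a limit. Here we carry them out on a single manifold and keep track of the dimension.

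Section \ref{sec:prelim} sets up the local group. In Section \ref{sec:rot} we show that a rotational part which is small must be extremely small. The argument uses an invariant cone, as in Buser's proof of the Bieberbach theorems \cite{Bu}, and needs no bound on the nilpotency step. In Section \ref{sec:trans} we run it again in a quotient, and find almost translations in all directions at scale $n^{O(n)}$. In Section \ref{sec:cover} we build a finite cover with almost trivial holonomy.

Sections \ref{sec:eigen} to \ref{sec:central} prove Theorem \ref{thm:poly}. In place of the Malcev embedding used in \cite{BK,Z}, we obtain the Lie group by solving the Maurer--Cartan equation. This idea is due to Ruh \cite{Ruh}. We start from eigenforms, as in \cite{ACGR}, and correct them by a fixed point argument in the style of Kuranishi \cite{Ku}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

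Throughout, $n\geq2$, and constants implied by $O(\cdot)$ are absolute. We write $\|\cdot\|$ for the operator norm, $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, and $[a,b]=aba^{-1}b^{-1}$ for group commutators. We fix
\[ \theta:=n^{-25},\qquad Q:=\theta^{-2n}. \]
An element of $\iso(\R^m)$ is a pair $(A,a)$, acting by $x\mapsto Ax+a$. For $\rho>0$ we represent it by the matrix
\[ \mu_\rho(A,a):=\begin{pmatrix}A&a/\rho\\0&1\end{pmatrix}. \]

\begin{lemma}\label{lem:powers}
Let $A\in O(m)$ with $m\leq n$.
\begin{enumerate}
\item There is an integer $1\leq q\leq Q/4$ with $\|A^q-I\|\leq\theta/2$.
\item If $\delta:=\|A-I\|\in(0,\theta]$, there is an integer $1\leq j\leq1/\delta$ with $2\theta\leq\|A^j-I\|\leq3\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dirichlet's pigeonhole argument, applied to the eigenvalues, gives the first item with $q\leq\lceil4\pi/\theta\rceil^n$. For the second, $\|A^j-I\|$ changes by at most $\delta$ when $j$ increases by one, and is at least $2\sin(1/4)>3\theta$ for $j=\lfloor1/\delta\rfloor$.
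\end{proof}

\subsection{Smoothing}

The following is the smoothing theorem of \cite{BMR}, with the dependence on $n$ recorded.

\begin{lemma}\label{lem:smooth}
Let $X$ be complete with $|\sec|\leq1$, and let $G\leq\iso(X)$ act cocompactly. Then $X$ has a $G$-invariant metric, $2$-bi-Lipschitz to the given one, with $|\Rm|,|\nabla\Rm|\leq n^{O(1)}$.
\end{lemma}

\begin{proof}
The Ricci flow exists as long as the curvature stays bounded \cite{Shi}, and it is $G$-invariant by uniqueness \cite{CZ}. With $\Delta_0=\operatorname{tr}\nabla^2$,
\begin{align*}
(\partial_t-\Delta_0)|\Rm|^2&\leq-2|\nabla\Rm|^2+c|\Rm|^3,\\
(\partial_t-\Delta_0)|\nabla\Rm|^2&\leq c|\Rm||\nabla\Rm|^2.
\end{align*}
Here $c=n^{O(1)}$, since the error terms consist of a bounded number of contractions. Initially $|\Rm|\leq n^{O(1)}$. Apply the maximum principle to $|\Rm|^2$ and to $|\Rm|^2+t|\nabla\Rm|^2$, and stop at a time $t=n^{-O(1)}$.
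\end{proof}

Until the end of Section \ref{sec:cover}, $X$ and $G$ are as in Theorem \ref{thm:equiv}. After smoothing, rescaling and renaming $C$, we may assume
\[ \diam(X/G)\leq1,\qquad|\Rm|\leq\eta^2,\qquad|\nabla\Rm|\leq\eta^3,\qquad\eta:=n^{-Cn}. \]
The constant $C$ is chosen last, and no implied constant depends on it. A quantity is \textit{moderate} if it is at most $n^{O(n)}$, and \textit{negligible} if it is at most $\eta^cn^{O(n)}$ for an absolute $c>0$. We write $a\approx b$ if $a-b$ is negligible. For $C$ large, a negligible quantity is smaller than the inverse of any given moderate one.

\subsection{The local group}\label{sec:local}

Fix $p\in X$, identify $T_pX$ with $\R^n$, and set $R_0:=1/(100\eta)$. On the ball $B$ of radius $10R_0$, the map $\exp_p$ is a local diffeomorphism, and we equip $B$ with the pulled back metric. The \textit{radial frame} on $B$ is obtained from the standard one at $0$ by parallel transport along rays. By the standard Jacobi field estimates (see \cite[Chapter 6]{BK}):
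\begin{enumerate}
\item[(J1)] At $x\in B$, the radial frame differs from the coordinate frame by $O(\eta^2|x|^2)$, and by at most $1/100$.
\item[(J2)] The connection form of the radial frame has norm $O(\eta^2|x|)$ at $x$.
\end{enumerate}

For $R\leq5R_0$, let $\Gamma(R)$ be the finite set of pairs $\gamma=(g,v)$ with $g\in G$, $|v|\leq R$ and $\exp_p(v)=gp$. We write $|\gamma|:=|v|$. By path lifting, $g$ lifts to a unique local isometry $\hat\gamma$ from the ball of radius $5R_0$ to $B$ with $\hat\gamma(0)=v$. Composition of lifts defines a product $\alpha\beta$ whenever $|\alpha|+|\beta|\leq5R_0$. It is associative, has inverses, and satisfies $|\alpha\beta|\leq|\alpha|+|\beta|$.

Let $r(\gamma)\in O(n)$ be the matrix of $d\hat\gamma_0$ in the radial frames, and set
\[ t(\gamma):=v,\qquad h(\gamma):=(r(\gamma),t(\gamma))\in\iso(\R^n). \]
Then $h(\gamma^{-1})=h(\gamma)^{-1}$. The next two lemmas are versions of the estimates in \cite[Sections 2.3 and 2.4]{BK}.

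\begin{lemma}\label{lem:product}
For every $x$ with $|x|\leq R_0$ there is $\gamma$ with $|t(\gamma)-x|\leq2$. If $s:=|\alpha|+|\beta|\leq R_0$ and $b:=\min\{|\alpha|,|\beta|\}$, then
\[ \|r(\alpha\beta)-r(\alpha)r(\beta)\|=O(\eta^2sb),\qquad|t(\alpha\beta)-t(\alpha)-r(\alpha)t(\beta)|=O(\eta^2s^2b). \]
\end{lemma}

\begin{proof}
For the first claim, lift a shortest path from $\exp_p(x)$ to $Gp$, starting at $x$.

The map $\hat\alpha$ sends the ray from $0$ to $t(\beta)$ to a geodesic of length $|\beta|$ from $t(\alpha)$ to $t(\alpha\beta)$. It sends the radial frame to a parallel frame along this geodesic. By (J2), the matrix of this parallel frame with respect to the radial one stays within $O(\eta^2s|\beta|)$ of $r(\alpha)$. This gives the first estimate with $|\beta|$ in place of $b$. Integrating the velocity of the geodesic and using (J1) gives the second. To get the estimates with $|\alpha|$ in place of $b$, apply these to $\beta^{-1}\alpha^{-1}$ and invert.
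\end{proof}

\begin{lemma}\label{lem:comm}
Let $0<\rho\leq\eta^{-3/4}$ and $\mu:=\mu_\rho\circ h$. For $\alpha,\beta\in\Gamma(\rho)$,
\[ \|\mu([\alpha,\beta])-[\mu(\alpha),\mu(\beta)]\|\leq O(\eta^2\rho^2)\,\|\mu(\beta)-I\|. \]
\end{lemma}

\begin{proof}
Set $b:=\|\mu(\beta)-I\|\geq|\beta|/\rho$ and $\beta':=\alpha\beta\alpha^{-1}$. Lemma \ref{lem:product}, applied to both sides of $\beta'\alpha=\alpha\beta$, gives
\[ \|\mu(\beta')-\mu(\alpha)\mu(\beta)\mu(\alpha)^{-1}\|\leq O(\eta^2\rho^2)\,(b+|\beta'|/\rho). \]
Since $|\beta'|/\rho\leq\|\mu(\beta')-I\|$ and $\eta\rho$ is tiny, this implies $|\beta'|/\rho=O(b)$. Now apply Lemma \ref{lem:product} to $\beta'\beta^{-1}$.
\end{proof}

\section{Small rotations}\label{sec:rot}

The aim of this section is the following dichotomy.

\begin{proposition}\label{prop:gap}
If $\gamma\in\Gamma(\eta^{-1/4})$ and $\|r(\gamma)-I\|\leq\theta$, then $\|r(\gamma)-I\|\leq\eta^{1/4}$.
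\end{proposition}

From a rotation of intermediate size we will produce a sequence of commutators that approaches the identity without reaching it. The two lemmas below are stated in a form that can be reused in Section \ref{sec:trans}.

\begin{definition}
Let $1\leq m\leq n$. A pair $(Y,Z)$ of real $(m+1)\times(m+1)$ matrices is \textit{persistent} if there are $U\in O(m+1)$ and unit vectors $w,z$ with
\begin{gather*}
\theta\leq\|U-I\|=|(U-I)w|\leq4\theta,\qquad Uz=z,\\
\|Y-U\|\leq\theta^2,\qquad\|Z\|\leq10\theta,\qquad|\langle Zz,w\rangle|\geq\theta/(2n).
\end{gather*}
\end{definition}

\begin{lemma}\label{lem:cone}
Let $(Y,Z_0)$ be persistent, and let $Z_1,\ldots,Z_K$ satisfy
\begin{equation}\label{eq:iter}
\|I+Z_{k+1}-[Y,I+Z_k]\|\leq\theta^2\|Z_k\|\quad\text{for }0\leq k<K.
\end{equation}
Then $\theta^{2K+2}\leq\|Z_K\|\leq(10\theta)^{K+1}$.
\end{lemma}

\begin{proof}
Let $LZ:=UZU^{-1}-Z$, so $\|LZ\|\leq8\theta\|Z\|$. We have the identity
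\[ [Y,I+Z]-I=(YZY^{-1}-Z)(I+Z)^{-1}. \]
Hence, as long as $\|Z_k\|\leq10\theta$, we get $\|Z_{k+1}-LZ_k\|\leq100\,\theta^2\|Z_k\|$. The upper bound follows by induction. In the Euclidean norm,
\[ |Z_{k+1}-LZ_k|\leq\tau|Z_k|,\qquad\tau:=200\,n\theta^2. \]

The operator $L$ is normal, and acts on a space of dimension at most $3n^2$. So there are $\lambda_-<\lambda_+$ in $[\theta/2,\theta]$ with $\lambda_+-\lambda_-\geq\theta/(8n^2)$ and no singular value of $L$ strictly between them. Let $P$ be the spectral projection for the singular values $\geq\lambda_+$. It commutes with $L$.

The matrix $wz^T$ is a singular vector of $L$ with singular value $\|U-I\|\geq\theta$. Therefore $|PZ_0|\geq\theta/(2n)$, while $|Z_0|\leq20n\theta$. With $\sigma:=1/(40n^2)$, the matrix $Z_0$ thus lies in the cone
\[ |PZ|\geq\sigma|(I-P)Z|. \]
If $Z_k$ lies in this cone, then $|Z_k|\leq2|PZ_k|/\sigma$, and so
\begin{align*}
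|PZ_{k+1}|&\geq(\lambda_+-2\tau/\sigma)|PZ_k|,\\
\sigma|(I-P)Z_{k+1}|&\leq(\lambda_-+2\tau)|PZ_k|.
\end{align*}
Since $n^{20}>256000$, we have $4\tau/\sigma\leq\theta/(8n^2)$. It follows that $Z_{k+1}$ lies in the cone and $|PZ_{k+1}|\geq(\theta/2)|PZ_k|$. Hence $\|Z_K\|\geq(\theta/2)^K\theta/(4n^2)\geq\theta^{2K+2}$.
\end{proof}

\begin{definition}
Let $1\leq m\leq n$ and $R\leq R_0$. A map $\varphi=(r_\varphi,t_\varphi):\Gamma(R)\to\iso(\R^m)$ is an \textit{almost action} if:
\begin{itemize}
\item For $|\alpha|+|\beta|\leq R$, each component of $\varphi(\alpha\beta)$ is within $\theta^4$ of the corresponding component of $\varphi(\alpha)\varphi(\beta)$.
\item $|t_\varphi(\gamma)|\leq|\gamma|$ for all $\gamma$.
\item For $x\in\R^m$ with $|x|\leq R-2$, there is $\gamma\in\Gamma(|x|+2)$ with $|t_\varphi(\gamma)-x|\leq2$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:pair}
Let $\ell\geq1$, and let $\varphi$ be an almost action on $\Gamma(4\ell\theta^{-2n-3})$. Assume some $\alpha\in\Gamma(\ell)$ satisfies $\theta\leq\|r_\varphi(\alpha)-I\|\leq4\theta$. Then there are $\rho\in[1,\ell\theta^{-2n-3}]$ and $\alpha',\beta\in\Gamma(3\rho)$ such that the pair
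\[ \big(\mu_\rho\varphi(\alpha'),\ \mu_\rho\varphi(\beta)-I\big) \]
is persistent.
\end{lemma}

\begin{proof}
Write $\varphi(\alpha)=(A,a)$ and $\delta:=\|A-I\|$. Pick a unit vector $u$ with $|(A-I)u|=\delta$. For $0\leq i\leq m$, set $s_i:=\ell\theta^{-2i-3}$ and choose $\gamma_i\in\Gamma(s_i+2)$ with $|t_\varphi(\gamma_i)-s_iu|\leq2$. Define
\begin{gather*}
\alpha_i:=\gamma_i^{-1}\alpha\gamma_i\in\Gamma(3s_i),\qquad B_i:=r_\varphi(\gamma_i),\\
A_i:=B_i^{-1}AB_i,\qquad w_i:=\delta^{-1}B_i^{-1}(A-I)u.
\end{gather*}
Each $w_i$ is a unit vector, and $|(A_i-I)w_i|=\delta$ because $A-I$ is normal. From $\gamma_i\alpha_i=\alpha\gamma_i$ we obtain
\[ \|r_\varphi(\alpha_i)-A_i\|\leq2\theta^4,\qquad|t_\varphi(\alpha_i)-s_i\delta w_i|\leq2\ell. \]

The $m+1$ vectors $w_i$ satisfy a non-trivial linear relation. Taking its inner product with the vector that has the largest coefficient, we find $i<j$ with $|\langle w_i,w_j\rangle|\geq1/m$. Set
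\[ \rho:=s_j,\qquad\alpha':=\alpha_i,\qquad\beta:=\alpha_j. \]
Then $s_i/\rho\leq\theta^2$ and $\ell/\rho\leq\theta^5$. The two estimates above show that the pair is persistent, with $U:=\mu_\rho(A_i,0)$, $w:=(w_i,0)$ and $z:=(0,1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Suppose $\delta:=\|r(\gamma)-I\|\in(\eta^{1/4},\theta]$. Let $j\leq\eta^{-1/4}$ be given by Lemma \ref{lem:powers}(2), and set $\alpha:=\gamma^j$ and $\ell:=\eta^{-1/2}$. Then $\alpha\in\Gamma(\ell)$, and $r(\alpha)\approx r(\gamma)^j$ by Lemma \ref{lem:product}. Thus $\theta\leq\|r(\alpha)-I\|\leq4\theta$.

By Lemma \ref{lem:product}, $h$ is an almost action on $\Gamma(4\ell\theta^{-2n-3})$, since the errors are at most $\eta^{1/2}n^{O(n)}$. Take $\rho,\alpha',\beta$ from Lemma \ref{lem:pair}, and define
\[ \beta_0:=\beta,\qquad\beta_{k+1}:=[\alpha',\beta_k],\qquad Z_k:=\mu_\rho h(\beta_k)-I. \]
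Persistence gives $|\alpha'|\leq\rho$, and we always have $|\beta_k|\leq\rho\|Z_k\|$. By induction, Lemmas \ref{lem:comm} and \ref{lem:cone} show that $\beta_k\in\Gamma(\rho)$ and that (\ref{eq:iter}) holds for every $k$. So the matrices $Z_k$ are non-zero and converge to $0$. This is impossible, since $\Gamma(\rho)$ is finite.
\end{proof}

\section{Finding translations}\label{sec:trans}

For moderate $R$, define the set of \textit{almost translations}
\[ \T(R):=\{\nu\in\Gamma(R)\mid\|r(\nu)-I\|\leq\theta\}. \]
By Proposition \ref{prop:gap}, its elements have $\|r(\nu)-I\|\leq\eta^{1/4}$. Together with Lemma \ref{lem:product}, this has two consequences. A product of moderately many almost translations is an almost translation, and $t$ is additive on such products up to an error $\eta^{1/4}n^{O(n)}$. Also, if $\gamma$ has moderate length, then $\gamma\nu\gamma^{-1}$ is an almost translation with
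\begin{equation}\label{eq:conj}
t(\gamma\nu\gamma^{-1})\approx r(\gamma)t(\nu).
\end{equation}

In this section we show that almost translations are abundant.

\begin{proposition}\label{prop:dense}
There is a moderate $D\geq1$ such that for each $y\in\R^n$ with $|y|\leq50D$, there is $\nu\in\T(51D)$ with $|t(\nu)-y|\leq D$.
\end{proposition}

\begin{proof}
Set $a_j:=10^j\theta^{-12n}$. Choose $k\in\{0,\ldots,n\}$ maximal such that there are $\nu_j\in\T(3a_j)$, $1\leq j\leq k$, whose vectors $v_j:=t(\nu_j)$ satisfy
\[ d\big(v_j,\operatorname{span}(v_1,\ldots,v_{j-1})\big)\geq a_j. \]
Let $V$ be the span of $v_1,\ldots,v_k$, let $W:=V^\perp$, and denote the orthogonal projections by $P_V$ and $P_W$.

Solving for the coefficients from the last one down, we see that each $x\in V$ equals $\sum x_jv_j$ with $|x_j|\leq4^n|x|$. Rounding the $x_j$ to integers moves $x$ by at most $\frac12\sum3a_j\leq\frac53a_k$. If $k=n$, the proposition follows with $D:=3a_n$, by taking $\nu$ to be a product of powers of the $\nu_j$.

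So assume that $m:=\dim W\geq1$. We will reach a contradiction.

\medskip
\noindent\textbf{Step 1:} Every $\nu\in\T(a_{k+1})$ satisfies $|P_Wt(\nu)|\leq\eta^{1/8}$.
\medskip

Suppose not. Square $\nu$, and multiply the result by powers of the $\nu_j$ so that the $V$-component of its translational part has norm at most $2a_k$. Repeat this operation until the $W$-component first has norm at least $a_{k+1}$.

At the end of each round the element has length at most $3a_{k+1}$. So the error in each round is at most $\eta^{1/4}n^{O(n)}\leq\eta^{1/8}/10$, and each round multiplies the norm of the $W$-component by a factor between $1.9$ and $2.1$. The process therefore ends, and it produces $\nu_{k+1}\in\T(3a_{k+1})$ with $d(t(\nu_{k+1}),V)\geq a_{k+1}$. This contradicts the maximality of $k$.

\medskip
\noindent\textbf{Step 2:} For every moderate $R$ there is an almost action $\varphi:\Gamma(R)\to\iso(W)$ with negligible errors. For each $\gamma\in\Gamma(\theta^{-10n})$ there is $1\leq q\leq Q/4$ with
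\begin{equation}\label{eq:torsion}
\varphi(\gamma)^q\approx\mathrm{Id}.
\end{equation}

Let $\gamma$ have moderate length. By (\ref{eq:conj}), $\gamma\nu_j\gamma^{-1}\in\T(a_{k+1})$, so Step 1 gives $P_Wr(\gamma)v_j\approx0$. Hence $P_Wr(\gamma)P_V\approx0$. Applying this to $\gamma^{-1}$ and transposing, we get $P_Vr(\gamma)P_W\approx0$.

Consequently $P_Wr(\gamma)|_W\approx r_\varphi(\gamma)$ for some $r_\varphi(\gamma)\in O(W)$. Set $t_\varphi:=P_W\circ t$. By Lemma \ref{lem:product}, $\varphi$ is an almost action with negligible errors.

For $\gamma\in\Gamma(\theta^{-10n})$, apply Lemma \ref{lem:powers}(1) to $r(\gamma)$. This gives $q\leq Q/4$ with $\gamma^q\in\T(\theta^{-12n})$. By Step 1, $\varphi(\gamma)^q\approx\varphi(\gamma^q)\approx\mathrm{Id}$.

\medskip
\noindent\textbf{Step 3:} No $\alpha\in\Gamma(\theta^{-5n})$ satisfies $\theta\leq\|r_\varphi(\alpha)-I\|\leq4\theta$.
\medskip

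Otherwise, take $\rho\leq\theta^{-9n}$, $\alpha'$ and $\beta$ from Lemma \ref{lem:pair}. Define
\[ \beta_0:=\beta,\qquad\beta_{i+1}:=[\alpha',\beta_i],\qquad Z_i:=\mu_\rho\varphi(\beta_i)-I, \]
up to the index $K:=4n$. We have $|\beta_i|\leq3\cdot4^i\rho\leq\theta^{-10n}$, so the left side of (\ref{eq:iter}) is negligible for each $i<K$. By induction, Lemma \ref{lem:cone} gives $\|Z_i\|\geq\theta^{2i+2}$, and so (\ref{eq:iter}) holds at the next step. We conclude that
\[ \theta^{8n+2}\leq\|Z_K\|\leq(10\theta)^{4n+1}\leq1/Q. \]
For every $1\leq q\leq Q/4$, the binomial formula then gives
\[ \|(I+Z_K)^q-I\|\geq q\|Z_K\|/2\geq\theta^{8n+2}/2. \]
This contradicts (\ref{eq:torsion}) for $\beta_K$.

\medskip
\noindent\textbf{Step 4:} There is $\gamma\in\Gamma(\theta^{-3n})$ with $\|r_\varphi(\gamma)-I\|\leq\theta$ and $|t_\varphi(\gamma)|\geq5$.
\medskip

By volume comparison in the space of matrices, $O(W)$ is covered by at most $(9/\theta)^{m^2}$ sets of diameter $\leq\theta/2$ in the operator norm. The grid $10\cdot\{0,\ldots,Q-1\}^m\subset W$ has $Q^m>(9/\theta)^{m^2}$ points. For each of them, choose an element of $\Gamma(10nQ+2)$ whose image under $t_\varphi$ is within $2$ of it. Two of these elements, $\gamma_1$ and $\gamma_2$, have rotational parts in the same set of the cover. Take $\gamma:=\gamma_1^{-1}\gamma_2$.

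\medskip
Finally, let $\gamma$ be as in Step 4 and set $\delta:=\|r_\varphi(\gamma)-I\|$. If $\delta>1/Q$, then by Lemma \ref{lem:powers}(2) some power $\gamma^j$ with $j\leq Q$ contradicts Step 3. If $\delta\leq1/Q$, then for $1\leq q\leq Q/4$ the translational part of $\varphi(\gamma)^q$ has norm
\[ \Big|\sum_{i=0}^{q-1}r_\varphi(\gamma)^it_\varphi(\gamma)\Big|\geq q(1-q\delta)|t_\varphi(\gamma)|>1, \]
which contradicts (\ref{eq:torsion}).
\end{proof}

\section{The holonomy cover}\label{sec:cover}

We now turn the local information into a finite cover by a monodromy argument (cf.\ \cite[Section 2.5]{Z}). Let $D$ be given by Proposition \ref{prop:dense}.

\begin{proposition}\label{prop:cover}
There is a normal subgroup $G'\leq G$ of finite index that acts freely on $X$, such that $M':=X/G'$ has diameter at most $4D$. Moreover, parallel transport around every loop in $M'$ of length $\leq32D$ based at the image of $p$ is $\approx I$.
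\end{proposition}

\begin{proof}
A \textit{route} to $x\in X$ is a pair $(g,c)$, where $g\in G$ and $c$ is a piecewise smooth path of length $\leq50D$ from $gp$ to $x$. Its \textit{frame} is the linear isometry $f(g,c):\R^n\to T_xX$ given by $dg_p$ followed by parallel transport along $c$.

Consider two routes $(g,c)$ and $(g',c')$ to $x$. The path that follows $c$ and then $c'$ backwards, translated by $g^{-1}$, lifts to a path in $B$ starting at $0$. Its endpoint defines $\gamma\in\Gamma(100D)$, and by (J2),
\begin{equation}\label{eq:frames}
f(g,c)^{-1}f(g',c')\approx r(\gamma).
\end{equation}
By Proposition \ref{prop:gap}, the distance between the two frames is either negligible or greater than $\theta/2$. Hence having frames within $\theta/2$ of each other is an equivalence relation on the routes to $x$. Let $F_x$ be the set of classes. It is finite and non-empty.

\medskip
\noindent\textbf{Claim:} Every class contains a route of length $\leq2D$.
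\medskip

Given $(g,c)$, lift $g^{-1}c$ to a path in $B$ from $0$ to a point $y$. Proposition \ref{prop:dense} provides an almost translation $\nu=(g_1,v)$ with $|v-y|\leq D$. Let $c_1$ be the image under $g\circ\exp_p$ of the straight segment from $v$ to $y$. Then $(gg_1,c_1)$ is a route to $x$ of length $\leq2D$. By (J2), its frame is $\approx f(g,c)r(\nu)\approx f(g,c)$. This proves the claim.

\medskip
By the claim, prolonging routes along a path of length $\leq1$ from $x$ to $x'$ defines a bijection $F_x\to F_{x'}$. Composing these, we get a bijection for every path. A sufficiently short loop acts trivially, since its holonomy is close to the identity. As $X$ is simply connected, the bijections depend only on the endpoints.

Call a \textit{sheet} a choice of one class in each $F_x$ that is compatible with these bijections. There are $|F_p|$ sheets, and $G$ permutes them by $g_1(g,c):=(g_1g,g_1c)$. Let $\Sigma$ be the sheet containing the constant route $(e,p)$, and let $G'$ be its stabilizer. A route $(g,c)$ is a prolongation of $(g,gp)$, so it belongs to the sheet $g\Sigma$.

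\textit{Normality.} Let $\gamma=(g_1,v)\in\Gamma(2D)$, and let $(g,c)$ be a route of length $\leq2D$. Preceding $c$ by the image under $g\circ\exp_p$ of the segment from $v$ to $0$, we get a route starting at $gg_1p$ with frame $f(g,c)r(\gamma)$. So right multiplication of frames by $r(\gamma)$ permutes the classes. It commutes with prolongation and with the action of $G$. By the claim and (\ref{eq:frames}), these multiplications carry $\Sigma$ to every sheet. Hence $G'$ fixes all sheets, and so it is normal of finite index.

\textit{Freeness.} If $g\in G'$ fixes $x$, then all powers of $dg_x$ preserve the class of $\Sigma$ at $x$, so they are within $\theta/2$ of the identity. By Lemma \ref{lem:powers}(2), $dg_x=I$, and so $g=e$.

\textit{Diameter.} The class of $\Sigma$ at $x$ contains a route $(g,c)$ of length $\leq2D$. Then $g\Sigma=\Sigma$, so $d(x,G'p)\leq2D$.

\textit{Holonomy.} A loop as in the statement lifts to a route $(g,c)$ to $p$ with $g\in G'$, and its holonomy is $f(g,c)$. This route belongs to $\Sigma$, so $f(g,c)\approx I$.
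\end{proof}

\section{Small eigenforms}\label{sec:eigen}

In this section and the next, $M$ is as in Theorem \ref{thm:poly}. A quantity is \textit{small} if it is at most $n^{O(1)}\kappa^c$ for an absolute $c>0$. The constant $C_1$ is chosen last. Integrals are taken with respect to the normalized volume.

Let $\Delta=dd^*+d^*d$ act on $k$-forms with $0\leq k\leq3$, and let $H_t:=e^{-t\Delta}$.

\begin{lemma}\label{lem:heat}
For $0<t\leq\kappa^{-1/3}$ and every continuous $k$-form $\beta$,
\[ \|H_t\beta\|_\infty\leq2\|\beta\|_\infty,\qquad\|\nabla H_t\beta\|_\infty\leq2t^{-1/2}\|\beta\|_\infty. \]
Moreover, the first positive eigenvalue of $\Delta$ on functions is greater than $1/25$.
\end{lemma}

\begin{proof}
We may assume $\beta$ is smooth. Write $\beta_t:=H_t\beta$. The Weitzenb\"ock formula and the Ricci identity give $\kappa_1\leq n^{O(1)}\kappa$ with
\begin{align*}
(\partial_t-\Delta_0)|\beta_t|^2&\leq-2|\nabla\beta_t|^2+2\kappa_1|\beta_t|^2,\\
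(\partial_t-\Delta_0)|\nabla\beta_t|^2&\leq\kappa_1\big(|\nabla\beta_t|^2+|\beta_t|^2\big).
\end{align*}
For $t\leq\kappa^{-1/3}$, the function $u:=|\beta_t|^2+t|\nabla\beta_t|^2$ thus satisfies $(\partial_t-\Delta_0)u\leq\kappa_1(2+t)u$. Since $\kappa_1\kappa^{-2/3}$ is small, the maximum principle gives both estimates.

An eigenfunction $f$ with eigenvalue $\lambda>0$ vanishes somewhere. Taking $t=16$, we get $\|f\|_\infty\leq\|\nabla f\|_\infty\leq\frac12e^{16\lambda}\|f\|_\infty$. Hence $\lambda\geq(\log2)/16>1/25$.
\end{proof}

\begin{lemma}\label{lem:frame}
There are Lipschitz $1$-forms $\xi^1,\ldots,\xi^n$ on $M$ that are pointwise orthonormal up to a small error, and satisfy $|\nabla\xi^i|\leq n^{O(1)}\kappa$.
\end{lemma}

\begin{proof}
For $x\in M$, let $S_x$ be the set of $v\in T_pM$ with $|v|<4$ and $\exp_p(v)=x$. Let $\tau_v$ be the coframe at $x$ obtained by transporting a fixed orthonormal coframe at $p$ along the geodesic $\exp_p(sv)$. With $\chi(v):=(4-|v|)^n$, define
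\[ \xi(x):=\sum_{v\in S_x}\chi(v)\tau_v\Big/\sum_{v\in S_x}\chi(v). \]
By hypothesis, the coframes $\tau_v$ with $v\in S_x$ are $\kappa$-close to each other. By (J2), their covariant derivatives are $O(\kappa)$. It remains to show that $\sum|d\chi|\leq17n\sum\chi$ on $S_x$.

Cover the ball of radius $4$ in $T_pM$ by $17^n$ Euclidean balls of radius $1/2$ centered in it. Since $\diam(M)\leq1$, each of these is mapped injectively into the ball of radius $3$ by a local deck transformation of $\exp_p$. As $\chi\geq1$ on the latter ball, $\#S_x\leq17^n\sum\chi$. By H\"older's inequality,
\[ \sum|d\chi|\leq n\sum\chi^{\frac{n-1}n}\leq n\Big(\sum\chi\Big)^{\frac{n-1}n}(\#S_x)^{\frac1n}\leq17n\sum\chi.\qedhere \]
\end{proof}

For $1\leq k\leq3$, let $E^k$ be the sum of the eigenspaces of $\Delta$ on $k$-forms with eigenvalue less than $1/50$. Let $\pi$ be the orthogonal projection onto $E^k$. Let $\G$ be the operator that vanishes on $E^k$ and inverts $\Delta$ on its orthogonal complement. Both $\pi$ and $\G$ commute with $d$.

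\begin{proposition}\label{prop:eigen}
For $1\leq k\leq3$ the following hold.
\begin{enumerate}
\item $\dim E^k=\binom nk$.
\item For $\beta\in E^k$, one has $\|\beta\|_\infty\leq n^{O(1)}\|\beta\|_2$ and $\|\nabla\beta\|_\infty\leq n^{O(1)}\kappa^{1/6}\|\beta\|_2$.
\item For every continuous $k$-form $\beta$, one has $\|d^*\G\beta\|_2\leq8\|\beta\|_2$ and $\|d^*\G\beta\|_\infty\leq n^{O(1)}\|\beta\|_\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Weitzenb\"ock formula,
\begin{equation}\label{eq:weitz}
\big|\langle\Delta\beta,\beta\rangle-\|\nabla\beta\|_2^2\big|\leq n^{O(1)}\kappa\|\beta\|_2^2.
\end{equation}
Write $\beta=\sum f_I\xi^I$ in the coframe of Lemma \ref{lem:frame}. If all the $f_I$ are constant, the Rayleigh quotient of $\beta$ is at most $n^{O(1)}\kappa$. If all the $f_I$ have mean zero, it is at least $1/50$, by the last part of Lemma \ref{lem:heat}. The min-max principle gives the first item, and shows that the eigenvalues in $E^k$ are at most $n^{O(1)}\kappa$.

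Let $\beta\in E^k$ be an eigenform. Lemma \ref{lem:heat} with $t=\kappa^{-1/3}$ gives $\|\nabla\beta\|_\infty\leq6\kappa^{1/6}\|\beta\|_\infty$. Since $\diam(M)\leq1$, this implies $\|\beta\|_\infty\leq2\|\beta\|_2$. As $\dim E^k\leq n^3$, the second item follows. In particular, $\pi$ has norm at most $n^{O(1)}$ on $L^\infty$.

The $L^2$ bound in the third item is immediate from the spectral theorem. For the other bound we may assume $\beta\perp E^k$. Let $t_0:=2000$ and $\beta':=H_{t_0}\beta$. Since $\beta'\perp E^k$, (\ref{eq:weitz}) gives $\|\beta'\|_2\leq8\|\nabla\beta'\|_\infty$. Hence
\[ \|\beta'\|_\infty\leq\|\beta'\|_2+\|\nabla\beta'\|_\infty\leq9\|\nabla\beta'\|_\infty\leq\tfrac12\|\beta\|_\infty. \]
Iterating, and using Lemma \ref{lem:heat} once more, we get
\[ \|\nabla H_{jt_0+s}\beta\|_\infty\leq2^{1-j}s^{-1/2}\|\beta\|_\infty\quad\text{for }j\geq0,\ 0<s\leq t_0. \]
The claim now follows from $d^*\G\beta=\int_0^\infty d^*H_t\beta\,dt$.
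\end{proof}

\section{Structure constants}\label{sec:mc}

Let $e=(e^1,\ldots,e^n)$ be an $L^2$-orthonormal basis of $E^1$. By Proposition \ref{prop:eigen}, the function $\langle e^i,e^j\rangle$ has small oscillation, and its mean is $\delta_{ij}$. So $e$ is a coframe, orthonormal up to a small error, and
\[ \|de\|_\infty\leq n^{O(1)}\kappa^{1/6}. \]
In this section we correct $e$ to a coframe with constant structure functions.

Let $\mathcal B$ be the set of continuous $\R^n$-valued $1$-forms $\omega$ with $\|\omega-e\|_\infty\leq\kappa^{1/12}$, where $\R^n$ carries the Euclidean norm. For $a\in\Lambda^k\R^n$ we write
\[ a\cdot\omega:=\sum_{i_1<\cdots<i_k}a_{i_1\cdots i_k}\,\omega^{i_1}\wedge\cdots\wedge\omega^{i_k}. \]
We use the same notation, componentwise, for $a\in\Lambda^k\R^n\otimes\R^n$.

\begin{lemma}\label{lem:iso}
For $\omega\in\mathcal B$ and $k=2,3$, the map $\Lambda^k\R^n\to E^k$ given by $a\mapsto\pi(a\cdot\omega)$ is bijective, and its inverse has norm at most $2$.
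\end{lemma}

\begin{proof}
Let $|a|=1$. The form $a\cdot e$ has $L^2$ norm $1$ up to a small error, and its covariant derivative is small. By (\ref{eq:weitz}), its component orthogonal to $E^k$ is small. Replacing $e$ by $\omega$ adds a small error. So $\|\pi(a\cdot\omega)\|_2\geq1/2$, and the two spaces have the same dimension.
\end{proof}

\begin{proposition}\label{prop:mc}
There are a smooth $\omega\in\mathcal B$ and a small $c\in\Lambda^2\R^n\otimes\R^n$ with
\[ d\omega+c\cdot\omega=0. \]
Moreover, for every isometry $f$ of $M$ there is $U\in O(n)$ with $f^*\omega=U\omega$.
\end{proposition}

\begin{proof}
The components of $de$ lie in $E^2$. By Lemma \ref{lem:iso}, for each $\omega\in\mathcal B$ there is a unique $c(\omega)$ with
\begin{equation}\label{eq:c}
\pi\big(c(\omega)\cdot\omega\big)=-de.
\end{equation}
Both the norm and the Lipschitz constant of $\omega\mapsto c(\omega)$ are at most $n^{O(1)}\kappa^{1/6}$. By Proposition \ref{prop:eigen}(3), the map
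\[ \Phi(\omega):=e-d^*\G\big(c(\omega)\cdot\omega\big) \]
sends $\mathcal B$ to itself and is a contraction. Let $\omega$ be its fixed point, and set $c:=c(\omega)$. Since $d^*\G$ is a pseudodifferential operator of order $-1$, bootstrapping shows that $\omega$ is smooth.

Set $\beta:=c\cdot\omega$ and $\Omega:=d\omega+\beta$. From $\beta=\pi\beta+dd^*\G\beta+d^*d\G\beta$ and (\ref{eq:c}), we get
\begin{equation}\label{eq:omega}
\Omega=d^*\G\,d\beta.
\end{equation}
In particular $\pi\Omega=0$, so $\pi\,d\beta=\pi\,d\Omega=0$. Differentiating $\beta$ and substituting $d\omega=\Omega-c\cdot\omega$, we find
\[ d\beta=\Psi+J\cdot\omega. \]
Here $\Psi$ is linear in $\Omega$, with $|\Psi|\leq n^{O(1)}|c||\Omega|$ pointwise, and $J\in\Lambda^3\R^n\otimes\R^n$ is constant. (Up to sign, $J$ is the Jacobiator of $c$.)

Applying $\pi$ gives $\pi(J\cdot\omega)=-\pi\Psi$, so $|J|\leq2\|\Psi\|_2$ by Lemma \ref{lem:iso}. Thus $\|d\beta\|_2\leq n^{O(1)}|c|\|\Omega\|_2$. By (\ref{eq:omega}) and Proposition \ref{prop:eigen}(3),
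\[ \|\Omega\|_2\leq n^{O(1)}|c|\,\|\Omega\|_2. \]
Since $c$ is small, $\Omega=0$.

Finally, an isometry $f$ preserves $E^1$ and its inner product, so $f^*e=Ue$ for some $U\in O(n)$. As $f^*$ commutes with $d$, $d^*$, $\pi$ and $\G$, the form $U^{-1}f^*\omega$ is another fixed point of $\Phi$ in $\mathcal B$. Hence it equals $\omega$.
\end{proof}

\section{Central directions}\label{sec:central}

It remains to see that the Lie algebra found above is nilpotent. We use the Zassenhaus argument in its inductive form (cf.\ \cite[Section 9]{BGT}, \cite[Section 7]{Z}), whose constant does not depend on the dimension.

\begin{lemma}\label{lem:nil}
There is an absolute $\delta_0>0$ with the following property. Let $N$ be a simply connected Lie group with a left invariant Riemannian metric for which the Lie bracket satisfies $|[x,y]|\leq\delta_0|x||y|$. If $\Lambda\leq N$ is discrete and $\diam(\Lambda\backslash N)\leq2$, then $N$ is nilpotent.
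\end{lemma}

\begin{proof}
We use induction on $\dim N$, the case of dimension $0$ being trivial. For $\delta_0$ small, the Baker--Campbell--Hausdorff series defines a local group law $x*y$ on the ball of radius $100$ in the Lie algebra, with
\begin{equation}\label{eq:bch}
\tfrac12|x-y|\leq|(-x)*y|\leq2|x-y|.
\end{equation}
On this ball the differential of $\exp$ is within $1/100$ of an isometry. So the set
\[ S:=\{x\mid|x|\leq16,\ \exp(x)\in\Lambda\} \]
is finite.

Let $u$ be a unit vector. By the diameter bound, there is $w$ with $|w|\leq3$ and $\exp(10u)\exp(w)\in\Lambda$. By (\ref{eq:bch}), $y:=(10u)*w$ satisfies $|y-10u|\leq6$. Thus $y\in S$ and $\langle y,u\rangle>0$. It follows that $S$ spans the Lie algebra.

Let $z$ be a shortest non-zero element of $S$. For $y\in S$, the vector $z':=e^{\ad y}z$ satisfies $\exp(z')\in\Lambda$ and $|z'-z|\leq|z|/4$. By (\ref{eq:bch}), $(-z)*z'$ is an element of $S$ shorter than $z$, so it vanishes, and $z'=z$. Since $\ad y$ has small norm, this forces $[y,z]=0$. Hence $z$ is central.

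The subgroup $Z:=\exp(\R z)$ is connected and normal. As $N$ is simply connected, $Z$ is closed and $N/Z$ is simply connected \cite[Chapter XII]{Ho}. The set $\Lambda Z=\Lambda\exp([0,1]z)$ is closed. So the image of $\Lambda$ in $N/Z$ is closed and countable, hence discrete. The quotient metric on $N/Z$ inherits both the bracket bound and the diameter bound. By induction $N/Z$ is nilpotent, and so is $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $\omega$ be given by Proposition \ref{prop:mc}. The dual vector fields are complete, and they span a Lie algebra with structure constants $c$. So the universal cover of $M$ is a simply connected Lie group $N$ on which $\omega$ lifts to the left invariant Maurer--Cartan form. Deck transformations preserve this form, so they are left translations, and $M=\Lambda\backslash N$.

The metric in which $\omega$ is orthonormal has diameter at most $2$, and $c$ is small. By Lemma \ref{lem:nil}, $N$ is nilpotent. A lift of an isometry of $M$ pulls back the Maurer--Cartan form to its composition with a constant matrix, so it is an affine map of $N$.
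\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Let $M'=X/G'$ be given by Proposition \ref{prop:cover}, and divide its distances by $4D$. Now $\diam(M')\leq1$. Since $D$ is moderate, $|\Rm|$ and $|\nabla\Rm|$ are negligible, and loops of length $\leq8$ at the base point have holonomy $\approx I$. If $C$ is large enough in terms of $C_1$, Theorem \ref{thm:poly} applies to $M'$.

It identifies the universal cover $X$ of $M'$ with a nilpotent Lie group on which $G'$ acts by left translations. Since $G'$ is normal in $G$, every element of $G$ is a lift of an isometry of $M'$, so it acts by an affine map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C$ be the constant of Theorem \ref{thm:equiv}. An $n^{-2Cn}$-flat manifold $M$ can be rescaled so that $|\sec|\leq1$ and $\diam(M)\leq n^{-Cn}$. Apply Theorem \ref{thm:equiv} to the action of $\pi_1(M)$ on the universal cover.
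\end{proof}

\end{document}
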